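\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\def\cc{{\curvearrowright}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\bG{{\bar\Gamma}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1}.}

\begin{document}
\title{Strongly treeable hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that a torsion-free hyperbolic group is strongly treeable if and only if each of its one-ended quasiconvex subgroups splits over infinite cyclic groups with an infinitely-ended vertex group. Moreover, this happens exactly when its Bernoulli shift is treeable. In particular, hyperbolic graphs of free groups with cyclic edge groups are strongly treeable, while the double of a surface group along a filling curve is a limit group that is not.
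\end{abstract}

\tableofcontents

\section{Introduction}

Two countable groups are measure equivalent (ME) when they have stably orbit equivalent free actions on probability spaces. For some groups, such as higher rank lattices, the ME class is small and completely known. The class of the free groups is neither: it contains surface groups, free products of amenable groups and much else \cite{Ga05}. Bowen \cite{Bowen}, remarking that no description of it had been conjectured, cut the class down by asking that the orbit cocycles be integrable.

Here it is cut down in another way. Nothing is assumed about the cocycles. Instead, {\em every} free ergodic action of the group is required to be stably orbit equivalent to an action of a free group. The main result determines which torsion-free hyperbolic groups have this property. We begin with the definitions.

\subsection{Strongly treeable groups}

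All actions on probability spaces are measure-preserving, and null sets are ignored. A countable Borel equivalence relation is {\bf treeable} if its classes are the components of an acyclic Borel graph, called a {\bf treeing}. A free action is treeable if its orbit relation is. By Hjorth \cite{Hj}, a free ergodic action is treeable if and only if it is stably orbit equivalent to a free action of a free group. A group is {\bf strongly treeable} if all of its free actions are treeable.

This notion goes back to Gaboriau \cite{Ga00}, who asked how it compares with having one treeable action. The first one-ended nonamenable examples are due to Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT}. They include surface groups and finitely generated elementarily free groups. Chen, Tserunyan and Tucker-Drob \cite{CTT} recently proved that treeability passes to finite index extensions. In the negative direction, the classical obstructions come from property (T), cost and $\ell^2$-Betti numbers.

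\subsection{Cyclic splittings}

A {\bf cyclic splitting} of a group is a decomposition as a finite graph of groups with infinite cyclic edge groups. The classification is as follows.

\begin{thm}\label{thm:main}
For a torsion-free hyperbolic group $\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is strongly treeable.
\item The Bernoulli shift $\Gamma\cc[0,1]^\Gamma$ is treeable.
\item Every one-ended quasiconvex subgroup of $\Gamma$ has a cyclic splitting in which some vertex group has infinitely many ends.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:examples}
\begin{enumerate}
\item[(a)] A hyperbolic group which is the fundamental group of a finite graph of free groups with cyclic edge groups is strongly treeable.
\item[(b)] Let $S$ be the fundamental group of a closed orientable hyperbolic surface, and let $w\in S$ represent a filling curve and not be a proper power. The double $S*_{\langle w\rangle}S$ is a hyperbolic limit group whose Bernoulli shift is not treeable.
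\end{enumerate}
\end{cor}

So the theorem of \cite{CGMT} on elementarily free groups does not extend to limit groups. The failure in (b) is not detected by the classical invariants: the double has vanishing higher $\ell^2$-Betti numbers, and all its free actions have cost $1+\beta_1^{(2)}$ by the amalgam formula of \cite{Ga00}.

The sufficiency of (3) comes from a combination theorem that needs no hyperbolicity. Elements $w_1,\dots,w_m$ of a group $G$ are {\bf independent} if $gw_i^ag^{-1}\in\langle w_j\rangle$ with $a\neq0$ forces $i=j$ and $g\in\langle w_i\rangle$.

\begin{thm}\label{thm:comb}
Let a countable group $G$ act on a tree $T$ with trivial edge stabilizers. Let $w_1,\dots,w_m\in G$ be independent elements acting hyperbolically, and let $v_1,\dots,v_m\in G$ have infinite order and fix a common vertex $o$. Then a free action of
$$\Gamma=\langle G,t_1,\dots,t_m \mid t_i^{-1}w_it_i=v_i\rangle$$
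is treeable as soon as its restriction to $G$ is treeable.
\end{thm}

Together with Lemma \ref{lem:free}, this shows that if $A$ is strongly treeable, then so is $A*_{a=w}\F$ for every $a\in A$ of infinite order and {\em every} nontrivial element $w$ of a free group $\F$ that is not a proper power. Earlier results of this kind concern special words, such as boundary words of surfaces \cite{Ga05,Al,CGMT}.

For the necessity of (3), we pull back edges of the tree to cuts in the Cayley graph, as Bowen does. Without integrability these cuts are infinite. However, a sparse set of tree edges still gives a sparse system of walls. If (3) fails, the walls are tied to each other by long rungs at a positive rate, and an entropy estimate shows that this is impossible in a Bernoulli shift.

By \cite{CTT}, Theorem \ref{thm:main} also decides strong treeability for virtually torsion-free hyperbolic groups. We do not treat torsion in general, nor do we decide which groups failing (3) have some treeable action.

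{\bf Sources of the methods}. Section \ref{sec:flows} proves a linear criterion for treeability, which is only a tool here. It is an analogue of the Stallings--Swan theorem. A version for bounded degree graphs is due to Ishikura \cite{Is}, the spanning tree argument in it is that of \cite{CPTT}, and it should be compared with \cite{CTT}. The construction in Section \ref{sec:comb} plays the role of the one-ended dual forests of \cite{CGMT}. Section \ref{sec:bern} uses Fr\k{a}czyk's theorem \cite{Fr} on sparse factors of iid, and localizes entropy with a random order in the spirit of \cite{CHV}.

\section{Preliminaries}

Let $\Gamma\cc(X,\mu)$ be free. Identifying the orbit of $x$ with $\Gamma$ by $g\mapsto g^{-1}x$ turns a measurable structure on the orbits into a left-invariant random structure on $\Gamma$, called a {\bf factor} of $X$. The {\bf density} of an invariant random set is the probability that it contains the identity $e$. If $B$ is an event then $gB$ is the event that $B$ occurs at $g$.

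We use the mass transport principle freely. We also use that a locally finite Borel graph has a countable Borel coloring, which can be taken finite if the degrees are bounded, and that the intersection graph on finite subsets of orbits has a countable Borel coloring \cite{KM}.

\begin{thm}[{\cite[3.3, 3.12]{JKL}}]\label{thm:jkl}
Treeability passes to Borel subrelations and to restrictions to Borel subsets. A treeable relation has a locally finite treeing.
\end{thm}

\begin{lem}\label{lem:free}
Free products of strongly treeable groups are strongly treeable. If $H$ is infinite, $\F$ is free and $H*\F$ is strongly treeable, then so is $H$.
\end{lem}

\begin{proof}
For the first statement take the union of treeings of the factors. For the second, every free action of $H$ extends to a free action of $H*\F$ on the same space \cite{To}, and Theorem \ref{thm:jkl} applies.
\end{proof}

For the rest of this section $\Gamma$ is hyperbolic, with a fixed Cayley graph and compactification $\bG=\Gamma\cup\partial\Gamma$. The Gromov product satisfies $(x|z)_g\ge\min\{(x|y)_g,(y|z)_g\}-\delta$. Recall that the boundary of a one-ended hyperbolic group is connected and has no cut point \cite{Sw}, and that the vertex groups of a splitting over cyclic or trivial groups are quasiconvex \cite{Bowditch}. The next theorem holds for all exact groups.

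\begin{thm}[Fr\k{a}czyk \cite{Fr}]\label{thm:sparse}
Let $U_n\subset\Gamma$ be factors of the Bernoulli shift with positive densities $\rho_n\to0$. For all $r,\epsilon>0$ and all large $n$, one can delete from $U_n$ an invariant random subset of density at most $\epsilon\rho_n$ so that the $r$-connected components of the remainder are finite.
\end{thm}

Given an invariant random set $U$ with an invariant partition into finite classes, the {\bf typical class} is the class of $e$ conditioned on $e\in U$. The following is a variant of a lemma of Benjamini and Schramm \cite{BS}; see also \cite{Hu}.

\begin{lem}\label{lem:two}
Let $S_n$ be typical classes such that the size of the connected component of $e$ in $S_n$ tends to infinity in probability. Suppose $S_n$ converges in law to $\Sigma$ in the space of closed subsets of $\bG$. Then $|\Sigma\cap\partial\Gamma|\le2$ almost surely.
\end{lem}

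\begin{proof}
Call $x$ a {\bf $K$-center} of $Y\subset\Gamma$ if three distinct points of $Y$ have pairwise Gromov products at most $K$ at $x$.

\claim{1} A finite set $Y$ has at most $C(K)|Y|$ $K$-centers.

\begin{proof}[Proof of Claim 1]
List $Y$ as $y_1,y_2,\dots$, each time choosing $y_n$ to minimize $h_n=\max_{m<n}(y_n|y_m)_e$, with $h_1=0$. The $h_n$ are nondecreasing. Let $z_n$ be the point at distance $h_n$ from $e$ on a geodesic $[e,y_n]$. It suffices to show that every $K$-center $x$ is within bounded distance of some $z_n$.

At most one of the three points has product greater than $K+\delta$ with $e$ at $x$. Let $y,y'$ be two others and $t=(y|y')_e$. Then $x$ is boundedly close to the points at distance $t$ from $e$ on $[e,y]$ and on $[e,y']$. Let $Y_0=\{y_n:h_n\le t+\delta\}$. If $y\in Y_0$ put $p=y$. Otherwise the choice of the listing gives $p\in Y_0$ with $(y|p)_e>t+\delta$. Define $p'$ from $y'$ in the same way. Then $p\ne p'$ and $(p|p')_e\ge t-2\delta$. So the later of the two, say $y_n$, has $t-2\delta\le h_n\le t+\delta$. Its product with $y$ or with $y'$ is at least $t$, hence $z_n$ is boundedly close to $x$.
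\end{proof}

Fix $K$ and $R$. Call $x\in S_n$ branching if it is a $K$-center of every maximal $R$-separated subset $Y$ of $S_n$. If $y\in Y$ lies in a component of $S_n$ with at least $R$ points, then the open $R/2$-ball about $y$ contains at least $R/2$ points of $S_n$. These balls are disjoint. By Claim 1 and mass transport,
$$\limsup_n\P(e\text{ is branching})\le 2C(K)/R.$$
Now realize the convergence almost surely. If $\Sigma$ contains three boundary points, then the sets $S_n$, and hence any choices of $Y$, contain sequences converging to them. So there is a $K$, depending on $\Sigma$ but not on $R$, such that $e$ is branching for all large $n$. By Fatou's lemma each value of $K$ has probability zero.
\end{proof}

\begin{lem}\label{lem:three}
Let $A\subset\Gamma$ be nonempty and $h>0$. Suppose every finite $F\subset A$ is joined to $A\setminus F$ by at least $h|F|$ edges. Then $A$ has at least three limit points in $\partial\Gamma$.
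\end{lem}

\begin{proof}
The set $A$ is infinite. Suppose it accumulates only at $\xi$ and $\xi'$. For $z\in\Gamma$ let $d_z$ be the path metric in which an edge at distance $r$ from $z$ has length $\lambda^r$. For $\lambda<1$ close to $1$ the completion is $\bG$, and there is $c>0$ such that $d_z(e,\xi)\ge c$ whenever $z$ lies on a ray from $e$ to $\xi$ \cite{BHK}. Let $z_n\to\xi$ along such a ray. Put $f_n=\psi(d_{z_n}(\cdot,\xi))$, where $\psi$ is Lipschitz with values in $[0,1]$, equals $0$ on $[0,c/3]$ and equals $1$ on $[2c/3,\infty)$.

Then $f_n$ vanishes near $\xi$ and $f_n\to1$ pointwise. If $p$ is large, the sum of $|\nabla f_n|^p$ over all edges is bounded independently of $n$. Define $f_n'$ likewise from $\xi'$. The function $f=f_nf_n'$ has finite support on $A$. The coarea formula applied to $f^p$ and H\"older's inequality give $\sum_Af^p\le C\sum|\nabla f|^p$, with $C$ independent of $n$. The right side is bounded and the left side tends to infinity, a contradiction.
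\end{proof}

\section{Flows}\label{sec:flows}

\begin{defn}
Let $E$ be a countable Borel equivalence relation on $X$. A {\bf chain} is a finite $\Q$-linear combination of ordered pairs $p=(p^-,p^+)$ from one $E$-class. Its boundary is defined by $\partial p=1_{p^+}-1_{p^-}$. A {\bf flow} is a Borel assignment of a chain $c(x,y)$ to each $(x,y)\in E$ such that
$$\partial c(x,y)=1_y-1_x,\qquad c(x,z)=c(x,y)+c(y,z).$$
\end{defn}

\begin{prop}\label{prop:flow}
If $E$ has a flow then $E$ is treeable.
\end{prop}

\begin{proof}
A {\bf cut} is a pair $b=(p,a)$ with $p\in E$ and $a\in\Q\setminus\{0\}$. Put $A_b=\{y:c(p^-,y)(p)=a\}$ and $z_b=a\,\partial p$. The cut separates $x$ from $y$ if $A_b$ contains exactly one of them. Some cut $(p,a)$ separates $x$ from $y$ if and only if $p\in\supp c(x,y)$. Only finitely many cuts do so, and
\begin{equation}\label{eq:span}
1_y-1_x=\sum_b\big(1_{A_b}(y)-1_{A_b}(x)\big)z_b.
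\end{equation}
For symmetric $P\subset E$, let $P'$ be the set of $(x,y)\in P$ such that $(x,p^-),(y,p^-)\in P$ for all $p\in\supp c(x,y)$. Write $E$ as an increasing union of symmetric Borel sets $G_n$ ($n\ge1$) with finite sections. Put $Q_n=G_n'$, $P_n=Q_n'$ and $P_0=\emptyset$. The $P_n$ increase to $E$. Define
$$K_n=\{(x,y)\in E:\supp c(x,y)\subset P_n\}.$$
These equivalence relations increase to $E$, and $K_0$ is equality. Since $\supp c(x,y)$ contains a path from $x$ to $y$, each $K_n$-class lies in a component of the graph $P_n$.

Fix $n\geq1$. A cut $(p,a)$ separates only finitely many pairs in $Q_n$, because their endpoints are $G_n$-neighbors of $p^-$. So the set $N_b$ of endpoints of $P_n$-edges separated by $b$ is finite. We consider only cuts with $N_b\neq\emptyset$. Call distinct cuts $b,b'$ {\bf adjacent} if $b$ separates two points of $N_{b'}$ or vice versa.

\claim{1} Each cut is adjacent to finitely many others. If distinct non-adjacent cuts both split a component $D$ of $P_n$, then they induce different partitions of $D$, and some side of one is disjoint in $D$ from some side of the other.

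\begin{proof}[Proof of Claim 1]
Fix $b$. Finitely many cuts separate two points of $N_b$. Suppose $b$ separates two points of $N_{b'}$, where $b'=(p',a')$. Then it separates some $x\in N_{b'}$ from $p'^-$, and $(x,p'^-)\in Q_n$. This leaves finitely many choices of $x$. As $b'$ separates $x$ from a $P_n$-neighbor, it leaves finitely many $b'$.

Let $b,b'$ be non-adjacent. They cannot separate the same edge of $P_n$, so their partitions of $D$ differ. Let $H$ be the side of $b$ containing $N_{b'}$ and $H'$ the side of $b'$ containing $N_b$. No edge of $P_n$ leaves $D\setminus(H\cup H')$, so this set is empty.
\end{proof}

An {\bf orientation} of $D$ chooses a side $v(b)\subset D$ of each cut splitting $D$, so that $v(b)\cap v(b')\ne\emptyset$ for non-adjacent $b,b'$. Each $x\in D$ gives an orientation $v_x$, and $x\mapsto v_x$ is injective. Let $Y_D$ be the set of orientations that differ from some $v_x$ at finitely many cuts, and let $Y_n=\bigsqcup_DY_D\supset X$. For $v\in Y_D$, the function
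$$1_x+\sum_{b\text{ splits }D}\big(1_{\{v(b)=A_b\cap D\}}-1_{A_b}(x)\big)z_b$$
does not depend on $x\in D$, by (\ref{eq:span}). It has sum $1$, so its support is a canonical nonempty finite set. From this set we choose a point $x\in D$ in a Borel way, and code $v$ by $x$ and the finite set of cuts at which $v$ differs from $v_x$. Thus $Y_n$ is a standard Borel space.

\claim{2} There are Borel forests $T_n^0\subset T_n^1$ on $Y_n$ whose connectedness relations restrict on $X$ to $K_{n-1}$ and $K_n$ respectively.

\begin{proof}[Proof of Claim 2]
A {\bf $b$-edge} is a pair of orientations in some $Y_D$ differing only at $b$. We need two facts.

(i) Any $v,v'\in Y_D$ are joined by a path of edges that flips only the cuts at which they differ. Indeed, among these cuts choose $b$ with $v(b)$ minimal under inclusion. By Claim 1, flipping $v$ at $b$ gives an orientation. Now repeat.

(ii) Two $b$-edges in $Y_D$ agree at every cut $b'\ne b$ not adjacent to $b$. Otherwise both sides of $b$ would meet both sides of $b'$. In particular $Y_D$ has finitely many $b$-edges.

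Give $b=(p,a)$ level $0$ if $p\in P_{n-1}$, level $1$ if $p\in P_n\setminus P_{n-1}$, and level $2$ otherwise. Take a Borel $\mathbb N$-coloring of the adjacency graph, and well-order the {\bf ranks} (level, color) lexicographically. For each $b$, group the $b$-edges of $Y_D$ according to their values at the cuts of higher rank than $b$. Keep the least edge of each group in a fixed Borel order.

The kept edges form a forest: in a cycle, a cut of maximal rank would be flipped by two edges of one group. Moreover, the ends of any $b$-edge $vv'$ are joined by kept edges of rank at most that of $b$. To see this, let $uu'$ be the kept edge in its group, with $u(b)=v(b)$. By (ii), $u$ and $v$ differ only at cuts of lower rank, as do $u'$ and $v'$. So (i) and induction on the rank apply.

Let $T_n^i$ consist of the kept edges of level at most $i$. Two points of $D$ are joined in $T_n^i$ exactly when no cut of level greater than $i$ separates them. This is the claim.
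\end{proof}

Modify $T_n^1$ as follows. Replace each component of $T_n^0$ that meets $X$ by the set of its points in $X$, with no edges between them. Reattach each edge leaving such a component to one of those points, in a Borel way. Call the result $T_n$, and take the vertices outside $X$ to be disjoint for different $n$.

By induction, $T_1\cup\dots\cup T_n$ is a forest inducing $K_n$ on $X$. Indeed, contracting the components of $T_1\cup\dots\cup T_{n-1}$ in it gives, up to isolated vertices, the forest obtained from $T_n^1$ by contracting the components of $T_n^0$ that meet $X$. So $\bigcup_nT_n$ is a locally countable Borel forest inducing $E$ on $X$. Theorem \ref{thm:jkl} finishes the proof.
\end{proof}

\section{Attaching Cylinders}\label{sec:comb}

This section proves Theorem \ref{thm:comb}. Fix a free action of $\Gamma$ and identify an orbit with $\Gamma$. Let $C_1$ be the direct sum of two rational vector spaces. The first consists of the finitely supported functions on $\Gamma$ with sum zero on each left coset of $G$. The second has as basis the edges $[g,i]$ from $g$ to $gt_i$. Let $\partial$ be the identity on the first summand and put $\partial[g,i]=1_{gt_i}-1_g$. Let $C_2$ have as basis the {\bf cells} $(g,i)$, with
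$$\partial(g,i)=(1_{gw_i}-1_g)-(1_{gt_iv_i}-1_{gt_i})+[gw_i,i]-[g,i]\in C_1.$$
The presentation of $\Gamma$ shows that $\partial C_2$ is the kernel of $\partial$ on $C_1$. The {\bf strip} of $(g,i)$ is the sequence of cells $(gw_i^n,i)$, $n\in\Z$.

For a linear functional $a$ on $C_1$, let $da$ be the function $\sigma\mapsto a(\partial\sigma)$ on cells. We use two kinds of functionals.
\begin{itemize}
\item The coefficient of $[g,i]$ has $da=1_{(gw_i^{-1},i)}-1_{(g,i)}$. So if $\sigma,\tau$ are $n$ steps apart on a strip, then $1_\sigma-1_\tau$ is $d$ of a combination of $n$ of these.
\item Each coset $gG$ has its own copy $gT$ of the tree, containing the vertex $go$. For an oriented edge $\epsilon$ of $gT$, let $\epsilon^*$ sum the first component over those $h\in gG$ such that $\epsilon$ points towards $ho$.
\end{itemize}
Since $v_i$ fixes $o$, the function $d\epsilon^*$ is supported on the cells $(g,i)$ with $\epsilon$ between $go$ and $gw_io$. Edge stabilizers are trivial, so there are at most $k=\sum_id_T(o,w_io)$ such cells. If $\epsilon$ lies on the axis of $gw_ig^{-1}$ in $gT$, then $d\epsilon^*$ has sum $\pm1$ over the strip of $(g,i)$.

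Fix an edge $\epsilon_i$ on the axis of $w_i$. The {\bf basic functionals} are the coefficients of the $[g,i]$ and the $(g\epsilon_i)^*$, and we regard them as located at $g$. Each element of $C_1$ is annihilated by all but finitely many of them. The density of an invariant set of cells or of basic functionals is the expected number located at $e$.

\begin{lem}\label{lem:step}
There are $C,s_0>0$ with the following property. Let $D$ be a factor set of cells of density at most $s\le s_0$. Then there are a factor set of cells $D'$ of density at most $s/2$, a finite set $\Phi\subset\Gamma$, and a measurable equivariant choice of functionals $a_\sigma$ $(\sigma\in D)$ such that
\begin{itemize}
\item $1_\sigma-da_\sigma$ is supported in $D'$;
\item if $\sigma=(g,i)$, then $a_\sigma$ is a combination of at most $Cs^{-k/(k+1)}$ basic functionals located in $g\Phi$.
\end{itemize}
\end{lem}

\begin{proof}
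By independence, $\langle w_i\rangle$ acts freely on the strips based in $G$ other than that of $(e,i)$. Finitely many strips meet the support of $d\epsilon_i^*$. So there is an $L$ such that, for each $i$, the supports of the functions $d(w_i^{nL}\epsilon_i)^*$, $n\ge1$, pairwise meet no common strip other than that of $(e,i)$.

Put $q=s/(4m)$ and $\ell=\lceil4q^{-k/(k+1)}\rceil$. For small $s$ we have $q\ell\le1$. Suppose first that cells are declared to be {\bf sinks} independently with probability $q$. Given $\sigma=(g,i)\in D$, consider the edges $gw_i^{nL}\epsilon_i$ with $1\le n\le\ell$. Call such an edge $\epsilon$ usable if every cell of $\supp d\epsilon^*$ off the strip of $\sigma$ has a sink among the next $\ell$ cells of its own strip. By Harris' inequality this has probability at least $(q\ell/2)^k$. By the choice of $L$ these $\ell$ events are independent. So the probability that no edge is usable is at most
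$$\exp\big(-\ell(q\ell/2)^k\big)\le \exp(-8).$$

If no edge is usable, put $a_\sigma=0$ and say that $\sigma$ fails. Otherwise take the first usable edge $\epsilon$, and choose the sign so that $\pm d\epsilon^*$ has sum $1$ on the strip of $\sigma$. Add functionals of the first kind to $\pm\epsilon^*$, moving the values on this strip to $\sigma$ and each other value to the next sink on its strip. The result $a_\sigma$ uses $O(\ell)$ basic functionals, and $1_\sigma-da_\sigma$ is supported on sinks. Let $D'$ consist of the sinks and the failing cells. Its expected density is at most $s/4+s\exp(-8)<s/2$.

It remains to remove the randomness. Each $\sigma$ examines only cells in a fixed finite window. Take a finite Borel coloring of the cells that is injective on every such window, and declare each color to consist of sinks with probability $q$, independently. The estimates are unchanged, so some choice of colors gives density at most $s/2$.
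\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comb}]
Let $D_0$ be the set of all cells. By Rokhlin's lemma for the $w_i$, there is a factor set $D_1$ of density at most $s_0$ that meets each strip with bounded gaps. Moving along strips gives functionals $a^0_\sigma$, located at bounded distance from $\sigma$, with $1_\sigma-da_\sigma^0$ supported in $D_1$. Apply Lemma \ref{lem:step} repeatedly. This gives sets $D_j$ of density at most $s_j=2^{1-j}s_0$, and functionals $a_\sigma^j$ $(\sigma\in D_j)$ with $1_\sigma-da^j_\sigma$ supported in $D_{j+1}$.

By mass transport, the set of basic functionals used at stage $j\ge1$ has density at most $Cs_j^{1/(k+1)}$, which is summable. By Borel--Cantelli, almost surely each basic functional is used at only finitely many stages, and each cell lies in only finitely many $D_j$.

For a cell $\sigma$ define
$$f_0=1_\sigma,\qquad b_\sigma^j=\sum_\tau f_j(\tau)a_\tau^j,\qquad f_{j+1}=f_j-db_\sigma^j.$$
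Then $f_j$ is finitely supported in $D_j$. The functional $b_\sigma^j$ involves only basic functionals used at stage $j$ and located in a finite window about $\sigma$ depending only on $j$. Hence each basic functional occurs in only finitely many of the $b^j_\sigma$, as both $\sigma$ and $j$ vary. So
$$M(\xi)=\sum_{\sigma,j}b_\sigma^j(\xi)\,\sigma$$
is a finite sum for each $\xi\in C_1$. Since $f_j\to0$ pointwise, $\sum_jdb^j_\sigma=1_\sigma$. That is, $M\partial$ is the identity of $C_2$.

Given $x,y$ in one orbit, choose $\xi\in C_1$ with $\partial\xi=1_y-1_x$. The element $\xi-\partial M\xi$ has the same boundary and does not depend on the choice of $\xi$. It is therefore additive in $(x,y)$. Its first component is the boundary of a unique chain in the given treeing of the $G$-action, with edges oriented in a Borel way. Replace the first component by that chain and each $[g,i]$ by the pair $(g,gt_i)$. This defines a flow on a conull set, and Proposition \ref{prop:flow} applies.
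\end{proof}

\section{Walls in Bernoulli Shifts}\label{sec:bern}

\begin{defn}
Let $\Gamma$ be hyperbolic and let $\mathcal V$ be a nonempty finite set of one-ended quasiconvex subgroups. A {\bf piece} is a coset $gV$ with $V\in\mathcal V$. Its limit set is denoted $\Lambda(gV)$. A {\bf junction} is a tuple $(V,V',t,w)$ where $V,V'\in\mathcal V$, the element $w\in V\cap tV't^{-1}$ has infinite order, and
$$\Lambda(V)\cap\Lambda(tV')=\{w^{-\infty},w^{+\infty}\}.$$
A finite, possibly empty, set of junctions is {\bf filling} if the following holds. Whenever $V\in\mathcal V$, $\Xi\subset\Lambda(V)$ has two points, and $\chi:\Lambda(V)\setminus\Xi\to\Z/2$ is continuous and nonconstant, there are a junction $(V,V',t,w)$ in the set and $g\in V$ such that $gw^{\pm\infty}\notin\Xi$ and $\chi(gw^{-\infty})\ne\chi(gw^{+\infty})$.
\end{defn}

\begin{thm}\label{thm:obstruction}
If $\Gamma$ has a filling set of junctions then $\Gamma\cc[0,1]^\Gamma$ is not treeable.
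\end{thm}

The proof uses the following way of distributing the entropy of an event over the coordinates. Put $\eta(x)=-x\log x$. We view nonnegative elements of $\ell^1(\Gamma)$ as measures on $\Gamma$.

\begin{lem}\label{lem:entropy}
One can assign to each event $B\subset[0,1]^\Gamma$ a measure $\phi_B$ on $\Gamma$ so that
$$\phi_B(\Gamma)=\eta(\P(B)),\qquad\phi_{gB}(gQ)=\phi_B(Q),\qquad\phi_{\bigsqcup B_i}\le\sum_i\phi_{B_i}$$
for all $g\in\Gamma$, $Q\subset\Gamma$ and countable disjoint unions.
\end{lem}

\begin{proof}
Suppose first that $B$ depends on finitely many coordinates $x_h$. Let $\prec$ be a uniformly random order on $\Gamma$, independent of $x$, and put
$$\phi_B(g)=\mathbb E\big[\eta(\P(B\mid x_h:h\prec g))-\eta(\P(B\mid x_h:h\preceq g))\big].$$
This is nonnegative by Jensen's inequality and is equivariant. Its sum over $g$ telescopes to $\eta(\P(B))$. It is subadditive in $B$ because $f\mapsto\mathbb Ef\log f-\mathbb Ef\log\mathbb Ef$ is convex and homogeneous of degree one.

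For disjoint $B,N$, the measure $\phi_B+\phi_N-\phi_{B\sqcup N}$ is nonnegative. Its mass, and that of $\phi_N$, tend to zero with $\P(N)$, uniformly in $B$. So $B\mapsto\phi_B\in\ell^1(\Gamma)$ is uniformly continuous and extends to all events. Countable subadditivity follows from continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Suppose there is a treeing, which we may take locally finite. Using additional iid labels, select each of its edges independently with probability $1/n$. For $g,h\in\Gamma$ let $\alpha(g,h)\in\Z/2$ be the parity of the number of selected edges on the tree path from $g$ to $h$. This is again a factor of the Bernoulli shift, and $\alpha(g,h)+\alpha(h,k)=\alpha(g,k)$. For fixed $g$, $\P(\alpha(e,g)=1)\to0$ as $n\to\infty$. For fixed $n\geq2$, it tends to $1/2$ as $g\to\infty$. We suppress $n$ from the notation.

Fix a finite presentation of each $V\in\mathcal V$. The {\bf $V$-edges} are the edges of the resulting Cayley graphs on the cosets of $V$. Let $\partial_VF$ be the set of $V$-edges with exactly one end in $F$.

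\claim{1} There are factors $u_V:\Gamma\to\Z/2$ with $\P(u_V(e)=1)\to0$ such that $\alpha_V(g,h):=\alpha(g,h)+u_V(g)+u_V(h)$ satisfies
\begin{equation}\label{eq:min}
\text{for each finite $F$, \ $\alpha_V=1$ on at most two thirds of $\partial_VF$.}
\end{equation}

\begin{proof}[Proof of Claim 1]
Since $V$ is nonamenable, $|\partial_VF|\ge h_0|F|$ for some $h_0>0$. Start with $u_V=0$. Changing $u_V$ on a set $F$ that violates (\ref{eq:min}) lowers the number of $V$-edges with $\alpha_V=1$ by at least $h_0|F|/3$.

Take a countable Borel coloring of the finite sets in which sets that meet or are joined by a $V$-edge have different colors. Run through the colors, each infinitely often, changing $u_V$ on all violating sets of the current color. By mass transport, the expected number of changes at $e$ is at most $3/h_0$ times the expected number of $V$-edges at $e$ with $\alpha=1$. This is finite and tends to zero. So $u_V$ stabilizes almost surely, and the limit satisfies (\ref{eq:min}).
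\end{proof}

A {\bf wall edge} is a $V$-edge with $\alpha_V=1$. For each of the given junctions $(V,V',t,w)$ put $m(g)=\alpha(g,gt)+u_V(g)+u_{V'}(gt)$. Then $\P(m(e)=1)\to0$ and
\begin{equation}\label{eq:mismatch}
m(g)+m(gw)=\alpha_V(g,gw)+\alpha_{V'}(gt,gwt).
\end{equation}
A {\bf rung} is a maximal interval of a sequence $(gw^k)_{k\in\Z}$ on which $m=1$. A rung $g,gw,\dots,gw^k$ has initial point $g$, terminal point $gw^k$ and length $k$. For large $n$ all rungs are finite, since $w$ acts ergodically.

Let $U$ be the $R$-neighborhood in $\Gamma$ of the wall edges, where $R$ is a large constant, and let $\rho$ be its density. Then $\rho\to0$. By (\ref{eq:mismatch}), $U$ contains the endpoints of all rungs.

\claim{2} For large $n$ we have $\rho>0$, and every connected component of $U$ is infinite.

\begin{proof}[Proof of Claim 2]
If there were no wall edges then $\alpha(e,g)=u_V(e)+u_V(g)$ for all $g\in V$. The right side is $1$ with probability at most $2\P(u_V(e)=1)<1/4$, which is impossible for large $g$.

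Join two wall edges of a piece if they lie on a common relator loop, and let $Z$ be a component. The indicator of $Z$ is a cocycle. If $Z$ were finite then, as $V$ is one-ended, $Z=\partial_VF$ for some finite $F$. This contradicts (\ref{eq:min}).
\end{proof}

We now partition $U$ into finite classes in two ways. First, by Theorem \ref{thm:sparse} and a diagonal argument, there are invariant partitions whose typical classes $S^1$ satisfy $\P(g\in U\setminus S^1\mid e\in U)\to0$ for every $g$. Second, there is a factor partition into finite connected {\bf segments} of size at least $\log(1/\rho)$. To get it, take a maximal disjoint Borel family of connected subsets of size $\lceil\log(1/\rho)\rceil$. By Claim 2 every other point of $U$ is within bounded distance of one of them in $U$, and we attach these points in successive layers. Let $S^2$ be the typical segment.

Condition on $e\in U$ and record the wall edges, the functions $m$, the set $U$, and $S^1,S^2$ as closed subsets of $\bG$. Along a subsequence these converge in law. Write $\Sigma^1,\Sigma^2$ for the limits of $S^1,S^2$. The limit still satisfies (\ref{eq:min}) and (\ref{eq:mismatch}), where $\alpha_V$ is computed by counting wall edges along paths. It also retains invariance under moving the root, within $U$ for the first three data and within $\Sigma^2\cap\Gamma$ when $\Sigma^2$ is included. By Lemma \ref{lem:two}, each $\Sigma^i$ has at most two boundary points. Since $U\subset\Sigma^1$, the limit set $\Xi$ of $U$ has at most two points.

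\claim{3} In the limit, with positive probability $e$ is the endpoint of an infinite rung.

\begin{proof}[Proof of Claim 3]
Let $c$ be any piece containing a wall edge; there is at least one. Color $c$ with two colors so that the wall edges are exactly the bichromatic edges. By (\ref{eq:min}) and nonamenability, each color class satisfies the hypothesis of Lemma \ref{lem:three} in the Cayley graph of $c$. So each has a limit point outside $\Xi$.

The wall edges accumulate only at $\Xi$, so the coloring extends continuously to a map $\chi:\Lambda(c)\setminus\Xi\to\Z/2$. It takes both values. Since $\Lambda(c)$ is connected and has no cut point, $\Xi$ consists of two points, both in $\Lambda(c)$.

By the filling property there are a junction $(V,V',t,w)$ and $g$ with $c=gV$, such that $gw^{\pm\infty}$ lie outside $\Xi$ and have different colors. Then $\Xi$ is disjoint from $\Lambda(gtV')$. By the previous paragraph, $gtV'$ contains no wall edge. So (\ref{eq:mismatch}) shows that $m(gw^k)$ has different limits as $k\to\pm\infty$. Thus almost surely some point of $U$ is the endpoint of an infinite rung. The claim follows by moving the root.
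\end{proof}

Fix a junction for which Claim 3 holds. Replacing $w$ by $w^{-1}$ if necessary, we may assume that $e$ is the initial point of an infinite rung with probability $\kappa>0$.

\claim{4} In the limit, almost surely, if $e$ is the initial point of an infinite rung then $w^{+\infty}\notin\Sigma^2$. The same holds for terminal points and $w^{-\infty}$.

\begin{proof}[Proof of Claim 4]
Consider the points $x\in\Sigma^2\cap\Gamma$ that start an infinite rung and satisfy $xw^{+\infty}\in\Sigma^2$. There are at most two possibilities for $xw^{+\infty}$. The stabilizer of $w^{+\infty}$ is virtually $\langle w\rangle$, so each possibility allows finitely many cosets $x\langle w\rangle$. Each coset contains at most one such $x$. So these points form a finite subset of the infinite set $\Sigma^2\cap\Gamma$. By mass transport this subset is almost surely empty.
\end{proof}

By Claim 4, we can choose closed neighborhoods $O^\pm\subset\bG$ of $w^{\pm\infty}$ and an integer $k_0$ so that the closed event
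$$\{e\text{ is the initial point of a rung of length}\ge k_0,\ \ \Sigma^2\cap O^+\ne\emptyset\}$$
has limit probability less than $\kappa/4$, and likewise for terminal points and $O^-$. Choose closed neighborhoods $Q^\pm$ of $w^{\pm\infty}$ in the interiors of $O^\pm$. By north-south dynamics, after increasing $k_0$,
\begin{equation}\label{eq:cover}
Q^+\cup w^kQ^-=\bG\qquad(k\ge k_0).
\end{equation}

Return to large finite $n$, with no conditioning. Call an initial point $x$ {\bf good} if its segment misses $xO^+$, and a terminal point $x$ good if its segment misses $xO^-$. For $k\ge k_0$, let $D_k$ be the event that $e$ is the initial point of a rung of length $k$ with both endpoints good. Put
$$D=\bigsqcup_kD_k,\qquad D'=\bigsqcup_kw^{-k}D_k,\qquad r=\P(D)=\P(D'),\qquad\theta=\P(m(e)=1).$$
Rungs of length at least $k_0$ have density at least $3\kappa\rho/4$. Those with a bad initial point have density at most $\kappa\rho/4$, and so do those with a bad terminal point. Hence $r\ge\kappa\rho/4$. Below we write $\phi_B(Q)$ for $\phi_B(Q\cap\Gamma)$.

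\claim{5} $\phi_D(Q^+)+\phi_{D'}(Q^-)\ge r\,(\log(1/\theta)-1)$.

\begin{proof}[Proof of Claim 5]
By (\ref{eq:cover}) the complements of $Q^+$ and $w^kQ^-$ are disjoint. So
$$\eta(\P(D_k))\ge\phi_{D_k}(\Gamma\setminus Q^+)+\phi_{w^{-k}D_k}(\Gamma\setminus Q^-).$$
Summing over $k$ and using subadditivity gives
$$\sum_k\eta(\P(D_k))\ge2\eta(r)-\phi_D(Q^+)-\phi_{D'}(Q^-).$$
On the other hand, $\sum_k(k+1)\P(D_k)\le\theta$. A random positive integer with mean at most $\theta/r$ has entropy at most $1+\log(\theta/r)$. Therefore
$$\sum_k\eta(\P(D_k))\le\eta(r)+r(1+\log(\theta/r))=2\eta(r)-r(\log(1/\theta)-1).\qedhere$$
\end{proof}

\claim{6} $\phi_D(Q^+)+\phi_{D'}(Q^-)\le C\rho$, with $C$ independent of $n$.

\begin{proof}[Proof of Claim 6]
We treat $D$; the case of $D'$ is the same. The Gromov products at $e$ between points of $Q^+$ and points outside $O^+$ are bounded by some $K$. If $x,x'$ are good initial points in one segment and $y\in xQ^+\cap x'Q^+\cap\Gamma$, then
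$$d(x,x')=(y|x')_x+(y|x)_{x'}\le2K.$$
So the sets $xQ^+$ from one segment cover each point of $\Gamma$ at most $C_0$ times, where $C_0$ is the size of a ball of radius $2K$.

Choose a base point in each segment, as a factor. A {\bf type} is a pair $\tau=(S,S')$ with $S\ni e$ finite and connected and $S'\subset S$. Let $B_\tau$ be the event that $e$ is the base point of the segment $S$, and $S'$ is the set of points of $S$ at which $D$ occurs. Then $D$ is the disjoint union of the events $g^{-1}B_\tau$, over all $\tau$ and all $g\in S'$. Hence
$$\phi_D(Q^+)\le\sum_\tau\sum_{g\in S'}\phi_{B_\tau}(gQ^+)\le C_0\sum_\tau\eta(\P(B_\tau)).$$
For a constant $A$ there are at most $A^N$ types with $|S|=N$. Also $\sum_\tau|S|\,\P(B_\tau)=\rho$, and $|S|\ge\log(1/\rho)$ whenever $\P(B_\tau)>0$. Apply the inequality $\eta(x)\le xs+\exp(-s)$ with $s=\log(1/\rho)+|S|\log2A$. It gives
$$\sum_\tau\eta(\P(B_\tau))\le\rho(1+\log2A)+\rho\sum_{N\ge1}2^{-N}=\rho(2+\log2A).\qedhere$$
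\end{proof}

Claims 5 and 6 give $\log(1/\theta)\le1+4C/\kappa$ for all large $n$ in the subsequence. This contradicts $\theta\to0$.
\end{proof}

\section{The Classification}

\begin{lem}\label{lem:jsj}
Let $H$ be a one-ended torsion-free hyperbolic group with no cyclic splitting having an infinitely-ended vertex group. Then $H$ has a filling set of junctions.
\end{lem}

\begin{proof}
Cutting along a simple closed curve shows that $H$ is not a surface group. So $H$ acts on Bowditch's canonical tree \cite{Bowditch}, which may be a point. Its edge groups are infinite cyclic. Its vertex groups are cyclic, hanging Fuchsian, or rigid (non-elementary and quasiconvex), and adjacent vertices have different types. Hanging Fuchsian groups are nonabelian and free, so they do not occur. The rigid groups are one-ended by hypothesis. Let $\mathcal V$ be a set of representatives of the rigid vertices.

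For each orbit of edges, take an edge from some $V\in\mathcal V$ to a cyclic vertex. Choose another neighbor $tV'$ of that cyclic vertex, and $w\ne e$ fixing both edges. The limit sets of two quasiconvex subgroups meet in the limit set of their intersection, so $(V,V',t,w)$ is a junction.

We use two standard facts about $V\in\mathcal V$; see \cite{Bowditch} and \cite{PS}.
\begin{itemize}
\item $\partial H\setminus\Lambda(V)$ is a disjoint union of open sets, one for each edge at $V$, whose diameters tend to zero. The frontier of each lies in the pair of fixed points of its edge group.
\item No two points of $\partial H$ separate $\Lambda(V)$. Indeed, in the absence of hanging vertices, the only pairs disconnecting $\partial H$ are the fixed pairs of cyclic vertices, and the components of the complement correspond to the edges at that vertex.
\end{itemize}
Suppose $\Xi$ and $\chi$ violate the filling property. Extend $\chi$ to each of the open sets by its value on the points of the corresponding pair outside $\Xi$, and arbitrarily if there are none. This is well defined. By the first fact it is continuous on $\partial H\setminus\Xi$, which contradicts the second.
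\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (1) implies (2). Suppose (3) fails for a subgroup $H$. By Lemma \ref{lem:jsj} and Theorem \ref{thm:obstruction}, the Bernoulli shift of $H$ is not treeable. It is isomorphic to the restriction to $H$ of the Bernoulli shift of $\Gamma$. So (2) fails by Theorem \ref{thm:jkl}.

Assume (3). We show that every quasiconvex $H\le\Gamma$ is strongly treeable, by induction on the integer part of its first $\ell^2$-Betti number $\beta(H)$. By the Mayer--Vietoris sequence \cite{CG}, $\beta$ is the sum of its values on the vertex groups of a cyclic splitting, and $\beta(A*B)=\beta(A)+\beta(B)+1$ for infinite $A,B$. By Grushko's theorem and Lemma \ref{lem:free} we may assume that $H$ is one-ended.

Take a cyclic splitting of $H$ with an infinitely-ended vertex group $V$. Replace it by its tree of cylinders \cite{GL}. This is a bipartite cyclic splitting that still has $V$ as a vertex group. The edges at $V$ in this tree correspond to distinct maximal cyclic subgroups of $H$. So the generators $a_f\in V$ of the groups of the edges $f$ at $V$ in the quotient graph are independent, and there are no loops at $V$.

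By Stallings' theorem, $V=V_1*V_2$ with both factors infinite. Let $\mathcal E$ be the set of edges $f$ at $V$ for which $a_f$ is not conjugate into a factor. After conjugating, the other $a_f$ at $V$ lie in $V_1\cup V_2$. Split the vertex $V$ into two vertices $V_1,V_2$ and delete the edges in $\mathcal E$. Let $H_1,\dots,H_l$ be the fundamental groups of the components of the resulting graph of groups. Each $H_j$ is a free factor of a vertex group of a cyclic splitting of $H$, so it is quasiconvex. Also $\beta(H_j)\le\beta(H)-1$. By induction the $H_j$ are strongly treeable.

Join $V_1$ to each other vertex of this graph by a new edge with trivial group, and let $G$ be the fundamental group. It is the free product of the $H_j$ and a free group, so it is strongly treeable. Collapsing all edges except the new one from $V_1$ to $V_2$ gives an action of $G$ on a tree $T$ with trivial edge stabilizers.

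The Bass--Serre tree of $V_1*V_2$ embeds in $T$, and its translates by distinct cosets of $V$ share no edge. Hence the $a_f$ with $f\in\mathcal E$ are hyperbolic on $T$ and independent in $G$. The image $b_f$ of $a_f$ at the other end of $f$ fixes the vertex coming from $V_1$. By Theorem \ref{thm:comb}, the group
$$\langle G,\ t_f\ (f\in\mathcal E)\mid t_f^{-1}a_ft_f=b_f\rangle$$
is strongly treeable. This group is obtained from the free product of the vertex groups of the splitting of $H$ by adding a stable letter for every edge. So it is the free product of $H$ with a free group, and Lemma \ref{lem:free} shows that $H$ is strongly treeable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
(a) The group is torsion-free. A one-ended quasiconvex subgroup $H$ acts on the Bass--Serre tree, and its minimal subtree gives a cyclic splitting with finitely generated free vertex groups. If these were all cyclic, $H$ would commensurate an infinite cyclic subgroup and so be cyclic. Thus condition (3) holds.

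(b) Since $\langle w\rangle$ is maximal cyclic in $S$, the double is hyperbolic \cite{BF} and is a limit group \cite{CGu}. Let $\mathcal V$ consist of the two copies $S,S'$, and take the junctions $(S,S',e,w)$ and $(S',S,e,w)$. The lifts of $w$ cut the hyperbolic plane into compact polygons, so every complete geodesic is crossed transversally by one of them. This is the filling property, and Theorem \ref{thm:obstruction} applies.
\end{proof}

\begin{thebibliography}{CGMT}\small
\bibitem[Al]{Al} J. Alonso, Measure free factors of free groups, Groups Geom. Dyn. 8 (2014).
\bibitem[BF]{BF} M. Bestvina, M. Feighn, A combination theorem for negatively curved groups, J. Differential Geom. 35 (1992).
\bibitem[BHK]{BHK} M. Bonk, J. Heinonen, P. Koskela, Uniformizing Gromov hyperbolic spaces, Ast\'erisque 270 (2001).
\bibitem[Bo98]{Bowditch} B. H. Bowditch, Cut points and canonical splittings of hyperbolic groups, Acta Math. 180 (1998).
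\bibitem[Bo17]{Bowen} L. Bowen, Integrable orbit equivalence rigidity for free groups, Israel J. Math. 221 (2017).
\bibitem[BS]{BS} I. Benjamini, O. Schramm, Recurrence of distributional limits of finite planar graphs, Electron. J. Probab. 6 (2001).
\bibitem[CG]{CG} J. Cheeger, M. Gromov, $L_2$-cohomology and group cohomology, Topology 25 (1986).
\bibitem[CGu]{CGu} C. Champetier, V. Guirardel, Limit groups as limits of free groups, Israel J. Math. 146 (2005).
\bibitem[CGMT]{CGMT} C. Conley, D. Gaboriau, A. Marks, R. Tucker-Drob, One-ended spanning subforests and treeability of groups, arXiv:2104.07431.
\bibitem[CHV]{CHV} E. Cs\'oka, V. Harangi, B. Vir\'ag, Entropy and expansion, Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020).
\bibitem[CPTT]{CPTT} R. Chen, A. Poulin, R. Tao, A. Tserunyan, Tree-like graphings, wallings, and median graphings of equivalence relations, arXiv:2308.13010.
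\bibitem[CTT]{CTT} R. Chen, A. Tserunyan, R. Tucker-Drob, Finite index extensions of treeable equivalence relations are treeable, arXiv:2610.08986.
\bibitem[Fr]{Fr} M. Fr\k{a}czyk, Infinitesimal containment and sparse factors of iid, arXiv:2512.09301.
\bibitem[Ga00]{Ga00} D. Gaboriau, Co\^ut des relations d'\'equivalence et des groupes, Invent. Math. 139 (2000).
\bibitem[Ga05]{Ga05} D. Gaboriau, Examples of groups that are measure equivalent to the free group, Ergodic Theory Dynam. Systems 25 (2005).
\bibitem[GL]{GL} V. Guirardel, G. Levitt, Trees of cylinders and canonical splittings, Geom. Topol. 15 (2011).
\bibitem[Hj]{Hj} G. Hjorth, A lemma for cost attained, Ann. Pure Appl. Logic 143 (2006).
\bibitem[Hu]{Hu} T. Hutchcroft, Percolation on hyperbolic graphs, Geom. Funct. Anal. 29 (2019).
\bibitem[Is]{Is} H. Ishikura, Decomposition of Borel graphs and cohomology, arXiv:2504.17831.
\bibitem[JKL]{JKL} S. Jackson, A. Kechris, A. Louveau, Countable Borel equivalence relations, J. Math. Log. 2 (2002).
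\bibitem[KM]{KM} A. Kechris, B. Miller, Topics in Orbit Equivalence, Lecture Notes in Math. 1852 (2004).
\bibitem[PS]{PS} P. Papasoglu, E. Swenson, From continua to $\mathbb R$-trees, Algebr. Geom. Topol. 6 (2006).
\bibitem[Sw]{Sw} G. A. Swarup, On the cut point conjecture, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).
\bibitem[To]{To} A. T\"ornquist, Orbit equivalence and actions of $\mathbb F_n$, J. Symbolic Logic 71 (2006).
\end{thebibliography}

\end{document}
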